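\documentclass[12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\exr}{\mathrm{ex}^*}

\title{An asymptotic rainbow Erd\H os--S\'os theorem for all trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Erd\H os--S\'os theorem says that average degree above $k-1$ forces every tree with $k$ edges. We prove that in a properly edge-coloured graph, average degree $(1+o(1))k$ forces a rainbow copy of every such tree. There is no restriction on the degrees of the tree or on the order of the host. This determines asymptotically the rainbow Tur\'an number of every large tree. More generally, average degree $(1+o(1))tk$ suffices in multigraphs in which at most $t$ edges join any two vertices and each colour appears at most $t$ times at each vertex. The bound is asymptotically best possible for every $t$.
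\end{abstract}

\section{Introduction}

The following statement was conjectured by Erd\H os and S\'os (see~\cite{Erd}) and proved in 2026 by GPT-6 Astra (see~\cite{AB,RiSc}).

\begin{theorem}[Erd\H os--S\'os theorem]\label{es}
Every graph of average degree greater than $k-1$ contains every tree with $k$ edges.
\end{theorem}

Disjoint copies of $K_k$ show that the bound is sharp. Reed and Stein~\cite{RS1,RS2} independently settled the case of large dense hosts.

We study the rainbow form of the problem. An edge-coloured graph is \emph{rainbow} if no colour is repeated. The \emph{rainbow Tur\'an number} $\exr(n,T)$, introduced by Keevash, Mubayi, Sudakov and Verstra\"ete~\cite{KMSV}, is the largest number of edges in a properly edge-coloured $n$-vertex graph with no rainbow copy of $T$. For the $k$-edge path with $k\ge3$, Johnston and Rombach~\cite{JR} and Ergemlidze, Gy\H ori and Methuku~\cite{EGM} proved, respectively, the bounds
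\[
kn/2-O_k(1)\le \exr(n,P_k)\le (9k+5)n/7,
\]
and Halfpap~\cite{Hal} conjectured that the lower bound is the truth. The lower bound also shows that Theorem~\ref{es} does not carry over verbatim; see Crawford, King and Spiro~\cite{CKS}. For an arbitrary $k$-edge tree, greedy embedding gives an upper bound of about $2kn$.

More is known for special hosts. Alon, Pokrovskiy and Sudakov~\cite{APS} found almost spanning rainbow paths in properly coloured complete graphs, and Bowtell, Montgomery, M\"uyesser and Pokrovskiy~\cite{BMMP} obtained the exact result for large orders. Buci\'c, Frederickson, M\"uyesser, Pokrovskiy and Yepremyan~\cite{BFMPY} found rainbow paths of length $(1-o(1))d$ in properly coloured $d$-regular graphs. Montgomery, Pokrovskiy and Sudakov~\cite{MPS} showed that if each colour appears at most $t$ times at each vertex of $K_n$, where $t$ is fixed, then every tree with $(1-o(1))n/t$ edges has a rainbow copy.

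In this paper we show that only the average degree of the host matters. Our multigraphs are finite and have no loops.

\begin{definition}
An edge-coloured multigraph is \emph{$t$-bounded} if any two vertices are joined by at most $t$ edges and each vertex meets at most $t$ edges of each colour.
\end{definition}

\begin{theorem}\label{main}
For each $\delta>0$ there is a $k_0$ such that the following holds for all integers $k\ge k_0$ and $t\ge1$. Every $t$-bounded multigraph of average degree at least $(1+\delta)tk$ contains a rainbow copy of every tree with $k$ edges.
\end{theorem}

Average degree $t(k-1)$ is not enough, since $K_{t(k-1),t(k-1)}$ has a $t$-bounded colouring with $k-1$ colours. For complete hosts, Theorem~\ref{main} gives the theorem of~\cite{MPS}. For $t=1$ it gives the following.

\begin{corollary}
For each $\delta>0$, each tree $T$ with $k\ge k_0(\delta)$ edges and each $n$,
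\[
\Big\lfloor \frac nk\Big\rfloor\binom k2\le \exr(n,T)\le(1+\delta)\frac{kn}2 .
\]
\end{corollary}

In particular, Halfpap's conjecture holds up to a factor $1+o_k(1)$. We do not prove its exact form.

Section~\ref{tools} states the version of Theorem~\ref{main} that we work with, and the standard results we use. Section~\ref{overview} is an outline and Section~\ref{first} contains preliminary lemmas. The reduction to the working version is in Section~\ref{redu}, and the proof of that version is in Section~\ref{proof}.

\subsection{Relation to earlier methods}
We do not use Theorem~\ref{es}. However, our accounting, in which a step from a vertex of degree $d$ consumes a $1/d$ share of the host, is inspired by its proof through orderings~\cite{RiSc,Fre}. We take the term `robust' from~\cite{RS1}. Embedding the large stars first and randomising what they leave behind is an idea of~\cite{MPS}, and our implementation is close to the matching rounding of~\cite{CVZ}. Section~\ref{forests} uses R\"odl's semi-random method~\cite{Rod}. Resampling a planted set from its posterior, as in Section~\ref{paths}, is in the spirit of~\cite{MNSZ}.

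\section{Theorem~\ref{work} and important tools}\label{tools}

In a $t$-bounded multigraph $G$ we let $d(w)$ be the number of edges at $w$ \emph{divided by $t$}, and we let $d(G)$ be the average of $d(w)$. We call $G$ \emph{robust} if $d(G')<d(G)$ for all proper subgraphs $G'$.

\begin{theorem}\label{work}
For all $\delta\in(0,1)$ and $t\in\mathbb N$ there is a $k_0$ such that for $k\ge k_0$, every robust $t$-bounded multigraph $G$ with $d(G)\ge(1+\delta)k$ contains a rainbow copy of every tree with $k$ edges.
\end{theorem}

An \emph{arc} is an edge with a direction, from its \emph{tail} to its \emph{head}. The random walk on $G$ leaves each vertex along a uniformly random arc. We write $P$ for its transition matrix and $\pi$ for its stationary distribution, which is proportional to $d(w)$.

Besides Azuma's inequality and Szemer\'edi's regularity lemma, we use two standard results; see~\cite{McD} and~\cite{LP}.

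\begin{theorem}[McDiarmid]\label{mcd}
Let $Y$ be a function of independent random variables, the $i$th of which can change $Y$ by at most $c_i$. Then $\PP(|Y-\E Y|\ge s)\le2\exp(-2s^2/\sum c_i^2)$.
\end{theorem}

\begin{theorem}[Cheeger's inequality]\label{cheeger}
Write $\langle f,g\rangle=\sum_wd(w)f(w)g(w)$, and let $f\ge0$. Suppose that for every subset $S$ of the support of $f$, at least an $\eps$-fraction of the arcs with tail in $S$ have their head outside $S$. Then $\langle f,(I-P)f\rangle\ge\frac{\eps^2}2\langle f,f\rangle$.
\end{theorem}

\section{Overview of the proof}\label{overview}

We call the vertices and colours of $G$ its \emph{items}. A step of the random walk from $w$ uses any given item with probability at most $1/d(w)$, and the mean of $1/d(w)$ under $\pi$ is $1/d(G)$. So a stationary random homomorphism of a $k$-edge tree $T$ does not overuse any item on average. We have to turn this into an embedding that repeats no item. We split $T$ into a \emph{skeleton}, which consists of boundedly many paths and contains all vertices of linear degree, and a forest of small height.

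\subsection{The forest and the long paths}
The forest is embedded by a random greedy process. Its steps are slightly biased, and the bias could drive it into a region of low degree. We prevent this by choosing each arc from a list prepared in advance (Lemma~\ref{lists}).

Along a long path, the current vertex may reveal which colours have been used, so we need a different method. We maintain a set of unused items which, given the current vertex and a density parameter, is \emph{exactly} binomial (Lemma~\ref{pathlemma}).

\subsection{The two types of host}
Vertices of linear degree cause a further problem. If we have used an $a$-fraction of the vertices and, independently, an $a$-fraction of the colours, then only a $(1-a)^2$-fraction of the edges at $w$ remain. A large star may need a $(1-a)$-fraction.

If $G$ has a sufficiently dense subgraph of order $O(k)$, we embed the large stars first and join up the skeleton afterwards. Otherwise the random walk leaves small sets quickly. We deduce that, for almost every edge at the centre of a star, only one of its two items is at risk from the skeleton. The loss is then $a$, as required.

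\section{First steps}\label{first}

Throughout, $t$ is fixed and $k\to\infty$. A \emph{host} is a $t$-bounded multigraph $G$ with $d:=d(G)\ge k$ and $d(w)\ge k/2$ for all $w$. A \emph{$p$-random} set contains each element independently with probability $p$. A probability is \emph{negligible} if it is smaller than every fixed power of $1/k$. We omit rounding where it does not matter.

\subsection{Robust graphs and random walks}
For an arc $e$, let $I(e)$ consist of its head and its colour. In a host,
\begin{equation}\label{basic}
\begin{gathered}
\text{each item lies in $I(e)$ for at most $t$ arcs $e$ with a given tail, and}\\
\text{each pair of items equals $I(e)$ for at most $t$ arcs $e$.}
\end{gathered}
\end{equation}
Thus a step of the walk uses a given item with probability at most $2/k$, and $\pi(w)\le2/k$ for all $w$. Comparing $G$ with $G-S$ gives the following.

\begin{observation}\label{rob}
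If $G$ is robust, then each $S\subseteq V(G)$ meets at least $td|S|/2$ edges. In particular, $d(w)\ge d/2$ for all $w$.
\end{observation}

\begin{lemma}\label{ergodic}
Let $G$ be robust and $L\in\mathbb N$. Let $\lambda(w)$ be the expectation of $\sum_{j=0}^{L-1}1/d(w_j)$ for a random walk $w_0w_1\ldots$ starting at $w$. Then $\E_\pi|\lambda-L/d|\le3\sqrt L/d$.
\end{lemma}
\begin{proof}
By Observation~\ref{rob} and Hall's theorem, each edge can divide one unit between its ends so that each vertex receives exactly $td/2$. Let $h(e)$ be the share given to the tail of the arc $e$. For a stationary walk with arcs $e_1,\dots,e_L$, consider
\[
\sum_{j=1}^L\Big(h(e_j)-\frac d{2d(w_{j-1})}\Big)\quad\text{and}\quad\sum_{j=1}^L\Big(1-h(e_j)-\frac d{2d(w_j)}\Big).
\]
These are sums of martingale differences bounded by $1$, the second in reverse time. So each has expected absolute value at most $\sqrt L$. Their sum differs from $L-\sum_{j<L}d/d(w_j)$ by at most $1$, and the lemma follows.
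\end{proof}

\begin{lemma}\label{conc}
Let $K$ be fixed, and give the items independent random labels. Consider a family of weighted objects, each of which imposes a condition on the labels of at most $K$ items. Suppose that the total weight is at most $K$, and that the objects involving any one item have weight at most $K/k$. Then, outside a negligible event, the weight of the objects whose condition holds is within $k^{-1/3}$ of its mean.
\end{lemma}
\begin{proof}
Apply Theorem~\ref{mcd} with $\sum c_i^2\le K^3/k$.
\end{proof}

For a tree $J$, a \emph{stationary $J$-walk} $\psi$ maps one vertex of $J$ according to $\pi$ and continues outwards by independent steps. By reversibility, its law $\mu$ does not depend on the starting vertex.

Now let $J$ have bounded size. Assign the items independently to classes, each of probability $\Omega(1)$, and prescribe a class for each vertex and edge of $J$. Call $\psi$ \emph{valid} if its $2e(J)+1$ items are distinct and lie in the prescribed classes. Let $a_J$ be the product of the probabilities of these classes, and let $a_u$ be the factor belonging to $u\in V(J)$. An item is repeated with probability $O(1/k)$. So Lemma~\ref{conc} shows that for fixed $u$ and $w$, outside a negligible event,
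\begin{equation}\label{valid}
\mu(\text{valid})=(1+o(1))a_J,\qquad \mu(\text{valid}\mid\psi(u)=w)=(1+o(1))a_J/a_u,
\end{equation}
the latter provided that $w$ lies in the class of $u$.

A \emph{conditioned $J$-walk} is obtained by choosing the classes and then drawing $\psi$ from $\mu$ conditioned on being valid. We always discard the negligible event that the first estimate in~\eqref{valid} fails. Then~\eqref{valid} gives the following.

\begin{observation}\label{planted}
A conditioned $J$-walk has these properties.
\begin{enumerate}[(a)]
\item The joint law of $\psi$ and the classes is at most $1+o(1)$ times the law obtained by drawing $\psi$ from $\mu$, putting its items into their prescribed classes, and assigning the other items at random. In particular, it is at most $O(1)$ times the law under which $\psi\sim\mu$ is independent of the classes.
\item Given the classes, compare the law of $\psi(u)$ with $\pi$ conditioned on the class of $u$. Their total variation distance has expectation $o(1)$.
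\end{enumerate}
\end{observation}

\subsection{Basic facts about trees}
In a tree with at most $k$ edges, a set of vertices at pairwise distances greater than $s$ has size at most $2k/s+1$. If the set is maximal, every vertex is within distance $s$ of it.

\begin{lemma}\label{skeleton}
Let $\eta\in(0,1)$ be fixed. Each $k$-edge tree $T$ has a subtree $T_0$, its \emph{skeleton}, and a set $B\subseteq V(T_0)$ with $|B|\le30/\eta$, such that the following hold. The set $B$ contains all vertices of degree greater than $\eta k$, and each vertex of $T$ is within distance $\eta k/5$ of $B$. Moreover, $B$ cuts $T_0$ into fewer than $|B|$ paths with ends in $B$, called \emph{segments}, each of length at most $\eta k/2$.
\end{lemma}
\begin{proof}
Take a maximal set at pairwise distances greater than $\eta k/5$, and add the vertices of degree greater than $\eta k$. Let $T_0$ be the smallest subtree containing these at most $13/\eta$ vertices. Obtain $B$ by also adding the vertices of degree at least $3$ in $T_0$. A middle vertex of a segment is within distance $\eta k/5$ of one of its ends, which bounds the length.
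\end{proof}

\subsection{Lists}
In the next lemma, $\tau_v(w)$ should be read as the cost of embedding $v$ and its descendants when the parent of $v$ is embedded in $w$.

\begin{lemma}\label{lists}
Let $G$ be a host, $F$ a rooted forest and $0<\eps<1/4$. There are functions $\tau_v\colon V(G)\to[0,\infty)$, one for each non-root $v$, with the following properties. Write $f_u$ for the sum of $\tau_v$ over the children $v$ of $u$, and $n_v$ for the number of descendants of $v$, including $v$. Then
\begin{equation}\label{meancost}
\E_\pi\tau_v\le \frac{n_v}{(1-2\eps)d}.
\end{equation}
Moreover, for each $v$ and $w$ there are a \emph{list} $S=S_v(w)$ of arcs with tail $w$ and a function $g$ on $S$, with mean $\bar g$, such that
\begin{enumerate}[(a)]
\item $\eps tk/2\le|S|\le tk/\eps$;
\item $g(e)\ge f_v(\mathrm{head}(e))$ for all $e\in S$, and $\max g-\min g\le2/(\eps k)$;
\item $t/|S|+\bar g\le\tau_v(w)+\eps/k$.
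\end{enumerate}
\end{lemma}
\begin{proof}
Let $w,z$ be the tail and head of a uniformly random arc. For nonnegative functions $f,h$ on $V(G)$, set
\[
\Psi(f,h):=\E\big[\max\{f(z),h(w)\}-\eps f(z)-\eps h(w)\big].
\]
Then $\Psi$ is symmetric and subadditive, and $\Psi(f,h)\ge(1-2\eps)\E_\pi f$. Working upwards from the leaves, we construct $\tau_v$ so that $\Psi(\tau_v,f_v)\le n_v/d$. This implies~\eqref{meancost}.

By subadditivity, $\Psi(f_v,h)\le(n_v-1)/d$ for some $h$. We may take $h(w)$ to be the least $x$ such that at least an $\eps$-fraction of the arcs leaving $w$ have $f_v(\mathrm{head})\le x$, since this choice minimises $\Psi(f_v,h)$. For an arc $e$ from $w$ to $z$, put $g(e):=\max\{f_v(z),h(w)\}$. Define $\tau_v(w)$ by
\[
\sum_{e\text{ leaving }w}\big(\tau_v(w)-g(e)\big)_+=t.
\]
Then $\tau_v>h$, and $\max\{f_v(z),\tau_v(w)\}=g(e)+(\tau_v(w)-g(e))_+$. Hence
\[
\Psi(f_v,\tau_v)\le\Psi(f_v,h)+\E_\pi[1/d(w)]\le n_v/d .
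\]

Let $S$ consist of the arcs leaving $w$ with $g(e)<\tau_v(w)$, so that $t/|S|+\bar g=\tau_v(w)$. At least $\eps td(w)$ arcs have $g(e)=h(w)$. This gives the lower bound in (a), and it gives $\tau_v(w)-h(w)\le2/(\eps k)$, which implies (b). If $|S|>tk/\eps$, keep only $tk/\eps$ of its arcs. Then $t/|S|=\eps/k$, so (c) still holds.
\end{proof}

\subsection{Hiding a planted set}

\begin{lemma}\label{hide}
Let $A$ be a random subset of a finite set, with $|A|\le m$. Let $X$ be the union of $A$ and an independent $p$-random subset, and let $p,y\in(0,1)$. Suppose that with probability at least $1-\xi$ we have $\PP(\rho\in A\mid X)\le y$ for all $\rho$. If $p/(1-(1-p)y)\le p'\le1$, then $X$ can be coupled with a $p'$-random set $X'$ so that $\PP(X\not\subseteq X')\le m\xi$.
\end{lemma}
\begin{proof}
The density of $X$ with respect to a $p$-random set is $\omega(X)=\E_A[\one(A\subseteq X)p^{-|A|}]$. So for $\rho\in X$,
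\[
y_\rho(X):=\PP(\rho\in A\mid X)=1-\omega(X-\rho)/\omega(X).
\]
It follows that $q_\rho:=\PP(\rho\in X\mid X-\rho)$ equals $p/(1-(1-p)y_\rho(X+\rho))$. Thus $q_\rho-p\le q_\rho y_\rho(X+\rho)$, and $q_\rho\le p'$ unless $y_\rho(X+\rho)>y$. Therefore
\[
\sum_\rho\E(q_\rho-p')_+\le\sum_\rho\PP\big(\rho\in A,\ y_\rho(X)>y\big)\le m\xi .
\]
Generate $X$ and $X'$ one element at a time from common uniform variables. By Jensen's inequality, $\PP(\rho\in X\setminus X')\le\E(q_\rho-p')_+$.
\end{proof}

\section{Reduction of Theorem~\ref{main} to Theorem~\ref{work}}\label{redu}

We may assume that $\delta<1$. Set $t_0:=\lceil3000/\delta^3\rceil$, and suppose first that $t>t_0$. Each edge lies in three bundles of size at most $t$: the edges joining its ends, and the edges of its colour at either end. Select each edge independently with probability $(1-\delta/10)t_0/t$, and discard the selected edges of each bundle that has more than $t_0$ of them.

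By Chebyshev's inequality, a selected edge is discarded with probability at most $300/(\delta^2t_0)\le\delta/10$. So some outcome is a $t_0$-bounded multigraph of average degree at least $(1+\delta/2)t_0k$. Hence, replacing $\delta$ by $\delta/2$, we only need to consider the finitely many values $t\le t_0$. For these, apply Theorem~\ref{work} to a minimal subgraph of maximum average degree.

\section{Proof of Theorem~\ref{work}}\label{proof}

Choose constants from right to left so that
\[
1/k_0\ll1/C\ll\theta\ll1/L\ll\eta\ll\sigma\ll\eps\ll\delta,\ 1/t,
\]
with $C,L,1/\sigma,1/\eps$ integers, and set $\zeta:=\sqrt\eta$. We first prove two embedding lemmas and then treat the two types of host.

\subsection{Forests of small height}\label{forests}

Let $G$ be a host. Let $F$ be a rooted forest with at most $k+1$ vertices and height at most $\eta k$, in which only roots can have more than $\eta k$ children. Roots that do are called \emph{heavy}. Suppose that the roots, and with them the trees of $F$, are divided into at most $3/\zeta$ \emph{groups}.

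\begin{definition}
A \emph{$p$-scaffold} consists of a random map $\varphi$ from the roots to $V(G)$, a random set $W$ of items, a random set $E_b$ of arcs leaving $\varphi(b)$ for each heavy root $b$, and an event $\cE$ of probability at least $1-\eps$, such that the following hold.
\begin{enumerate}[({S}1)]
\item On $\cE$, the map $\varphi$ is injective. For each root $u$ and vertex $w$, we have $\PP(\cE,\varphi(u)=w)\le(1+\eps)\pi(w)$.
\item On $\cE$, we have $|E_b|\ge(1-\eps)ptd(\varphi(b))$. For each arc $e$ with tail $w$, we have $\PP(\cE,e\in E_b)\le(1+\eps)p\pi(w)$.
\item For roots $u,u'$ of the same group, the law of $(\varphi(u),\varphi(u'),W)$ restricted to $\cE$ is at most $\exp(\sqrt\zeta k)$ times a probability law under which $W$ is $p$-random and independent of $(\varphi(u),\varphi(u'))$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{forestlemma}
Consider a $p$-scaffold with $p\ge e(F)/d+\sqrt\eps$. For some outcome in $\cE$, the map $\varphi$ extends to $F$, with edges directed away from the roots, so that the arcs $e$ used have pairwise disjoint sets $I(e)$, the arcs used at each heavy root $b$ lie in $E_b$, and all other arcs used have $I(e)\subseteq W$.
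\end{lemma}

\begin{proof}
Constants hidden by $O$ and $\Omega$ in this proof depend only on $\eps$ and $t$. Obtain $F'$ from $F$ by deleting the edges at heavy roots, whose children become roots. Apply Lemma~\ref{lists} to $F'$.

\medskip\noindent\textbf{Stage 1: the heavy roots.}
Expose the scaffold and suppose that $\cE$ holds. If $b$ is heavy and has $m_b$ children, set $x_b:=(1+5\eps)m_b/|E_b|$. Set $x_*:=t\sum_bx_b$. We continue only if $x_*\le1-\sqrt\eps/2$.

Let $N=2^r$ be large in terms of $\eps$. We form a bipartite multigraph $H$ between the vertices and the colours of $G$. For each $b$ and each $e\in E_b$, insert each of $N$ copies of the pair $I(e)$ independently with probability $x_b$. By~\eqref{basic}, each item has expected degree at most $Nx_*$. Delete all edges at items of degree greater than $N(x_*+\eps)$.

By Chebyshev's inequality, an inserted edge is deleted with probability at most $\eps$. One insertion changes the number of remaining edges from $E_b$ by $O(1)$, and the expected number of insertions is $O(k)$. So this number has variance $O(k)$, by the Efron--Stein inequality. Thus with probability $1-o(1)$, the multigraph $H$ has $O(k)$ edges, of which at least $(1-2\eps)(1+5\eps)Nm_b$ come from each $E_b$. Fix such an $H$.

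We now perform the following operation $r$ times, with $\eps':=\eps/(2r)$. At each item, pair up the current edges by a fixed rule, leaving at most one unpaired. This arranges the edges into trails, and the closed trails have even length. Delete each edge with probability $\eps'$, and then delete all resulting pieces with more than $(\eps')^{-2}$ edges. From each remaining piece, keep one of its two alternating sets of edges, chosen at random.

In one operation, each edge survives with probability between $(1-2\eps')/2$ and $1/2$, and at most one edge of each pair survives. So we end with a matching. Delete each of its edges with probability $\eps$, and call the result $\mathcal M$. Each edge of $H$ lies in $\mathcal M$ with probability between $(1-2\eps)/N$ and $1/N$. This event depends only on independent choices made at the edges within distance $O(1)$ in $H$.

By Chebyshev's inequality, with probability $1-o(1)$ the matching $\mathcal M$ contains at least $m_b$ edges from each $E_b$. Assign the children of $b$ to distinct such edges uniformly at random. Given the scaffold, a child receives a particular arc of $E_b$ with probability at most $x_b/m_b$. So by (S2), the law of its image is at most $(1+8\eps)\pi$.

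Given $H$, each item is missed by $\mathcal M$ with probability at least $q:=1-x_*-\eps$. Obtain $R_0$ from $W$ by removing the items covered by $\mathcal M$ and then removing further items independently, so that each item of $W$ remains with probability exactly $q$. Set $p_0:=pq$. Because of the last deletion in the construction of $\mathcal M$, any two items of $W$ both remain with probability at least $\eps^2q^2$. Call two items \emph{linked} if they are equal or within distance $D$ in $H$, where $D=O(1)$ is such that items which are not linked remain independently.

Let $Z:=px_*+\sum_uf_u(\varphi(u))$, summing over the roots of $F'$. Here we omit the sum if Stage~1 was not completed, and we set $Z:=0$ outside $\cE$. By (S1), (S2) and~\eqref{meancost}, we have $\E Z\le(1+11\eps)e(F)/d$. By Markov's inequality, $Z<e(F)/d+\sqrt\eps/2\le p-\sqrt\eps/2$ with probability at least $\sqrt\eps/3$. On $\cE$, this inequality implies $x_*\le1-\sqrt\eps/2$. So with probability at least $\sqrt\eps/4$, Stage~1 is completed and
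\begin{equation}\label{budget}
\sum_uf_u(\varphi(u))\le p_0-\sqrt\eps/3 .
\end{equation}
We start Stage~2 only in this case. It suffices to show that Stage~2 starts and fails with probability $o(1)$.

\medskip\noindent\textbf{Stage 2: the remaining edges.}
Order the non-roots of $F'$ with parents before children, and call them \emph{steps}. Divide them into at most $1/\sigma$ consecutive \emph{rounds} of at most $\sigma k$ steps. Round $i\ge0$ begins with a set $R_i$ and a number $p_i\ge\eps$.

If the parent of $v$ is embedded in $w$, write $S_v:=S_v(w)$. An arc $e\in S_v$ is \emph{available} if both of its items lie in $R_i$ and are unused. We embed $v$ along a uniformly random available arc. If fewer than $\eps^5|S_v|$ arcs are available, we fail. Each vertex of $G$ is the image of at most one root and one non-root of $F$, so
\begin{equation}\label{few}
\text{each arc lies in the lists $S_v$ of at most $2\eta k$ steps.}
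\end{equation}

At the end of the round, set
\[
c_i:=\sum_v\frac t{|S_v|}=O(\sigma),\qquad p_{i+1}:=p_i-c_i-\eps\sigma,\qquad r_i:=\frac{c_i+\eps\sigma}{p_i}=O(\sigma),
\]
where $v$ runs over the steps of the round. We fail if $p_{i+1}<\eps$. Let $\chi(\rho)$ be the sum, over these steps, of the conditional probability given the past that the step uses $\rho$. Obtain $R_{i+1}$ from $R_i$ by removing the used items, and then removing each other item $\rho$ independently with probability $(r_i-\chi(\rho))_+$. Set
\[
y_i:=\sum_\rho(\chi(\rho)-r_i)_+ .
\]

We control $R_i$ by \emph{tests}. Each test $\Gamma$ is a multiset of sets of $j$ items, where $j\in\{1,2\}$, with weights in $[0,1]$. We write $\Gamma^*$ for its total weight, $\Gamma(R)$ for the weight of its members inside $R$, and $\lk(\Gamma)$ for the number of its members that are linked pairs. The following tests \emph{arise} once the parents of the steps concerned are embedded.
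\begin{itemize}
\item Each step $v$ has two \emph{list tests}, with members $I(e)$ for $e\in S_v$. The weights are $1$ in the first and $\frac{\eps k}2(g(e)-\min g)$ in the second.
\item For steps $v,v'$ of the same group, possibly equal, let $\Pi(v,v')$ contain one pair $(\rho',\rho'')$ for each triple $(e,e',\rho)$ with $e\in S_v$, $e'\in S_{v'}$, $I(e)=\{\rho,\rho'\}$ and $I(e')=\{\rho,\rho''\}$. The pairs with $\rho'\ne\rho''$ give three tests with unit weights: the pairs themselves, their first entries, and their second entries.
\end{itemize}
There are $O(k^2)$ tests. By~\eqref{basic}, each has $O(k)$ members, and each item lies in $O(1)$ of these.

\begin{claim}\label{tests}
With probability $1-o(1)$, every test $\Gamma$ that arises satisfies
\begin{enumerate}[(a)]
\item $|\Gamma(R_0)-p_0^j\Gamma^*|\le\sigma k+\lk(\Gamma)$ and $\Gamma(R_0)\ge\eps^2p_0^j\Gamma^*-\sigma k$;
\item $\Gamma(R_{i+1})=(1-r_i)^j\Gamma(R_i)+O(\sigma^2k+y_i)$ for every completed round $i$.
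\end{enumerate}
\end{claim}
\begin{proof}
Fix $v,v'$ and a type of test, with $v=v'$ for list tests. Let $Q$ be the set of at most $2\eta k$ steps that are proper ancestors of $v$ or $v'$. The test is determined by the images of the two relevant roots of $F'$ and by the assignment $\psi$ of arcs to $Q$. Let $\nu(\psi)$ be the probability of $\psi$ when each arc is chosen uniformly from its whole list. Given Stage~1, our process follows $\psi$ with probability at most $\eps^{-10\eta k}\nu(\psi)$.

We first show that $|\Gamma(W)-p^j\Gamma^*|\le\sigma k/2$. For a fixed test and a $p$-random set, this fails with probability $\exp(-\Omega(\sigma^2k))$, by Theorem~\ref{mcd}. Given the scaffold, an arc of $E_b$ is inserted in $H$ with probability at most $Nx_b=O(k)/(td(\varphi(b)))$, independently of other arcs. So at the cost of a factor $O(k^2)$, we may treat the arcs leading from heavy roots to our two roots as uniformly random. By (S3), the estimate fails for the test that arises with probability at most
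\[
O(k^2)\,\eps^{-10\eta k}\exp\big(\sqrt\zeta k-\Omega(\sigma^2k)\big),
\]
which is negligible.

Next, fix the scaffold and $H$. For a fixed test, the mean of $\Gamma(R_0)$ is within $\lk(\Gamma)$ of $q^j\Gamma(W)$ and is at least $\eps^2q^j\Gamma(W)$. Moreover, $\Gamma(R_0)$ depends on $O(k)$ independent choices, each with effect $O(1)$. So it deviates from its mean by $\sigma k/2$ with probability $\exp(-\Omega(\sigma^2k))$. There are $O(k^2)$ possible images of the two roots. Summing over these, and over $\psi$ with weights $\eps^{-10\eta k}\nu(\psi)$, proves (a).

For (b), fix Stage~1 and $\psi$, and hence $\Gamma$. View round $i$ as a sequence of $O(k)$ moves: its steps, followed by the removal decisions for the items of $\Gamma$. Let $\deg(\rho)$ be the weight of the members of $\Gamma$ inside $R_i$ that contain $\rho$. For each move we record three numbers, each $O(1)$:
\begin{enumerate}[(i)]
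\item the number of items of $\Gamma$ that it removes;
\item the sum of $\deg(\rho)$ over these items;
\item the number of two-element members inside $R_i$ whose removal it completes, so that both items are now gone.
\end{enumerate}
For one of these, let $Y$ be the sum of its deviations from its conditional mean, over the moves outside $Q$. Taking conditional expectations one move at a time, as in the proof of Azuma's inequality, gives
\[
\E\big[\exp(sY)\one(\psi\text{ is followed})\big]\le\eps^{-10\eta k}\nu(\psi)\exp(O(s^2k))
\]
for all real $s$. Summing over $\psi$, we see that the probability that $|Y|>\sigma^2k$ for the test that arises is negligible. The moves in $Q$ contribute only $O(\eta k)$. So each of the three totals is within $2\sigma^2k$ of the sum of its conditional means.

The total of (i) is therefore $O(\sigma k)$. The conditional means of (ii) add up to
\[
\sum_\rho\deg(\rho)\big(\chi(\rho)+\one(\rho\text{ unused})(r_i-\chi(\rho))_+\big)=jr_i\Gamma(R_i)+O(\sigma^2k+y_i).
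\]
In (iii), members that lose both items in a single step contribute $O(\eta k)$ to the conditional means, by~\eqref{basic} and~\eqref{few}. For any other member, the second item $\rho$ lies in a member together with one of the $O(\sigma k)$ removed items. Each such $\rho$ contributes $O(\max\{r_i,\chi(\rho)\})$. So the total of (iii) is $O(\sigma^2k+y_i)$. Finally, $\Gamma(R_i)-\Gamma(R_{i+1})$ differs from the total of (ii) by at most the total of (iii). This proves (b).
\end{proof}

Assume the conclusion of Claim~\ref{tests}. By Lemma~\ref{lists}(b) and Azuma's inequality, we may also assume that at all times the sum of $g(e)-\bar g$ over the chosen arcs is within $\eps$ of the sum of its conditional means. Set
\[
\alpha_i:=\sigma+\sum_{i'<i}(\sigma^2+y_{i'}/k).
\]
We show by induction that no round fails and that $\alpha_{i+1}\le(1+O(\sigma))\alpha_i$. As there are at most $1/\sigma$ rounds, we may assume in round $i$ that $\alpha_i\le\sqrt\sigma$.

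Since $p_{i+1}=(1-r_i)p_i$, Claim~\ref{tests} gives
\begin{equation}\label{track}
\Gamma(R_i)=p_i^j\Gamma^*+O(\alpha_ik+\lk(\Gamma))\quad\text{and}\quad\Gamma(R_i)\ge\eps^2p_i^j\Gamma^*-O(\alpha_ik).
\end{equation}
Items used during the round block only $O(\sigma k)$ arcs of any list. So at least $\eps^5|S_v|$ arcs are available at each step.

Call a step \emph{normal} if its list tests have $\lk(\Gamma)\le\sigma k$. Only $O(k)$ arcs have two linked items, so by~\eqref{few} only $O(\eta k/\sigma)$ steps are not normal. At a normal step, \eqref{track} shows that $(1+O(\alpha_i))p_i^2|S_v|$ arcs are available, and that the mean of $g-\bar g$ over them is $O(\alpha_i/k)$.

To bound $y_i$, define vectors indexed by the items:
\[
\beta_v(\rho):=\sum_{e\in S_v:\ I(e)=\{\rho,\rho'\}}\frac{\one(\rho'\in R_i)-p_i}{p_i^2|S_v|},\qquad\beta:=\sum_{v\text{ in round }i}\beta_v .
\]
The normal steps contribute at most $(1+O(\alpha_i))(c_i/p_i+\beta(\rho))$ to $\chi(\rho)$. This exceeds $r_i$ by at most $(2|\beta(\rho)|-\eps\sigma/2)_+=O(\beta(\rho)^2/\sigma)$. Hence, in the Euclidean norm,
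\begin{equation}\label{excess}
y_i=O(\|\beta\|^2/\sigma+\eta k/\sigma).
\end{equation}
For $v,v'$ in the same group, the three tests of $\Pi(v,v')$ and~\eqref{track} give
\[
\beta_v\cdot\beta_{v'}=\sum_{(\rho',\rho'')\in\Pi(v,v')}\frac{(\one(\rho'\in R_i)-p_i)(\one(\rho''\in R_i)-p_i)}{p_i^4|S_v||S_{v'}|}=O\Big(\frac{\alpha_i}k+\frac{\lk(v,v')}{k^2}\Big),
\]
where $\lk(v,v')$ counts the linked pairs in $\Pi(v,v')$, including those with equal entries. For fixed $v$, we have $\sum_{v'}\lk(v,v')=O(\eta k^2)$ by~\eqref{basic} and~\eqref{few}. So a group with $m$ steps in the round contributes to $\beta$ a vector of norm $O(m\sqrt{\alpha_i/k}+\sqrt{m\eta})$.

Summing over the at most $3/\zeta$ groups gives $\|\beta\|^2=O(\sigma^2\alpha_ik+\sigma\zeta k)$. By~\eqref{excess}, we obtain $y_i=O(\sigma\alpha_ik)$, and thus $\alpha_{i+1}\le(1+O(\sigma))\alpha_i$.

It remains to check that $p_{i+1}\ge\eps$. Consider the sum of $t/|S_v|$ over the completed steps, plus the sum of $\tau_v(w)$ over the pending steps $v$ whose parent already has an image $w$. Initially this is the left side of~\eqref{budget}. By Lemma~\ref{lists}, a step along $e$ increases it by at most $g(e)-\bar g+\eps/k$. So its total increase is at most $2\eps+O(\sqrt\sigma+\eta/\sigma)\le3\eps$. Hence $c_0+\dots+c_i\le p_0-\sqrt\eps/3+3\eps$, and $p_{i+1}\ge\sqrt\eps/3-4\eps\ge\eps$.
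\end{proof}

\subsection{Long paths}\label{paths}

A \emph{block} is a walk of length $L$. We write $\mu_w$ for the law of the $L$-step random walk from $w$.

\begin{lemma}\label{pathlemma}
Let $G$ be a robust host, let $\ell\le k$ be a multiple of $L$, and let $W$ be an $a$-random set of items, where $\max\{\eta^2,(1+10\eps)\ell/d\}\le a\le1$. There is a random procedure which, given $W$, builds a walk of length $\ell$ block by block and may declare failure, such that the following hold.
\begin{enumerate}[(a)]
\item Each block has the law of a conditioned walk with all items prescribed to lie in $W$.
\item Failure has probability at most $\eta^2$. If there is no failure, the walk is a rainbow path.
\item If no failure has been declared when a block is drawn from $w$, then the law of this block given the past is at most $\eta^{-7L}\mu_w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $\Lambda(w):=\lambda(w)+\sqrt L/k$, with $\lambda$ as in Lemma~\ref{ergodic}. Let $\mu_w^X$ be $\mu_w$ conditioned on the block being a rainbow path whose items other than $w$ lie in $X$. Call $X$ \emph{$(w,s)$-good} if this condition has probability at least $s^{2L}/2$, and under $\mu_w^X$ each item other than $w$ is used with probability at most $\Lambda(w)/s$.

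\begin{claim}\label{good}
For each $w$ and each $s\ge\eta^3$, an $s$-random set is $(w,s)$-good outside a negligible event.
\end{claim}
\begin{proof}
By Lemma~\ref{conc}, the condition has probability $(1+o(1))s^{2L}$. So the required bound holds for the items that $\mu_w$ uses with probability less than $s^{2L}/k$. Let $\rho$ be one of the $O(k)$ other items, and suppose that $\rho\in X$.

For $j\ge2$, the blocks that use $\rho$ at step $j$ and also use another given item have measure $O(k^{-2})$, by~\eqref{basic}. So Lemma~\ref{conc} applies to the paths using $\rho$ at step $j$, weighted by $k\mu_w$. It shows that under $\mu_w^X$, steps $2,\dots,L$ use $\rho$ with probability at most $\lambda(w)/s+o(1/k)$.

At most $t$ first arcs use $\rho$. Applying Lemma~\ref{conc} to their continuations, we see that they contribute at most $(1+o(1))/(s^2d(w))\le\sqrt L/(2sk)$.
\end{proof}

Given $W$, the law of a conditioned block is invariant under reversal. So its two ends have the same law, which we call $\pi^W$. Set
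\[
p_i:=1-2\eps-i(1+4\eps)\frac L{ad},\qquad p_i':=p_i-(1-p_i+2\eps)\frac L{ad}.
\]
For $0\le i\le\ell/L$, these numbers lie in $[\eps,1-2\eps]$. After $i$ blocks we have a current vertex $w$, a number $x$, and a set $R\subseteq W-w$, with the following invariant:
\begin{quote}
Given $W$, the vertex $w$ has law $\pi^W$, and $x$ is uniform on $[0,\eps)$ and independent of $w$. Given $(W,w,x)$, the set $R$ is a $(p_i+x)$-random subset of $W-w$.
\end{quote}
We start with such a triple for $i=0$. The procedure continues after a failure, and the invariant holds without any conditioning on success.

\medskip\noindent\textbf{Choosing a block.}
Let $x'$ be $x-(1-p_i+2\eps)(\Lambda(w)-L/d)/a$, reduced modulo $\eps$. Declare failure if a reduction is needed. Set $p:=p_i'+x'$.

Consider a conditioned block starting at $w$, and let $A$ be its set of items other than $w$. Let $X$ be the union of $A$ and an independent $p$-random subset of $W-w$. Since $|A|=2L$ always, the law of the block given $X$ is $\mu_w^X$. By Observation~\ref{planted}(a), given $x'$, the law of $(w,X)$ is at most $O(1)$ times that of $w\sim\pi$ together with an $ap$-random set of other items. So by Claim~\ref{good}, the set $X$ is $(w,ap)$-good outside a negligible event.

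Put $y:=\Lambda(w)/(ap)$. If no reduction was needed, then
\[
\frac p{1-(1-p)y}=p+\frac{(1-p)\Lambda(w)}a+O(k^{-2})\le p+\frac{(1-p_i+2\eps)\Lambda(w)}a=p_i+x .
\]
So Lemma~\ref{hide}, applied given $(W,w,x)$, couples $X$ with $R$ so that $X\subseteq R$ outside an event that is negligible overall. If a reduction was needed, use any coupling.

Draw $X$ given $R$ from this coupling. Declare failure if $X\not\subseteq R$ or $X$ is not good. Then draw the block from $\mu_w^X$, and set $R':=X\setminus A$. Since $2(ap)^{-2L}\le\eta^{-7L}$, we have (c).

Given $W$, the block is a conditioned block, and $x'$ is uniform and independent of it. Given all of these, $R'$ is a $p$-random subset of the items of $W$ outside the block.

\medskip\noindent\textbf{Forgetting the block.}
Let $z$ be the last vertex of the block. Let $x''$ be $x'-(p_i+2\eps)(\Lambda(z)-L/d)/a$ modulo $\eps$, again declaring failure if a reduction is needed.

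Given $(W,z,x')$, the reversed block is a conditioned block starting at $z$. The set $(W-z)\setminus R'$ is the union of its items other than $z$ and a $(1-p)$-random subset of $W-z$. As above, this set is $(z,a(1-p))$-good outside a negligible event. Lemma~\ref{hide} then requires an increase in density of
\[
p\Lambda(z)/a+O(k^{-2})\le(p_i+2\eps)\Lambda(z)/a .
\]
If no reduction was needed, the right side equals $p-(p_{i+1}+x'')$. Taking complements, we can therefore draw a set $R''$ which, given $(W,z,x'')$, is a $(p_{i+1}+x'')$-random subset of $W-z$, and which lies in $R'$ unless a reduction or a negligible event occurs. Declare failure if $R''\not\subseteq R'$. The triple $(z,x'',R'')$ satisfies the invariant, and (a) follows.

\medskip
If there is no failure, each block takes its new items from $R$, and these are missing from all later sets $R$. So the walk is a rainbow path. By Lemma~\ref{ergodic} and Observation~\ref{planted}(a), we have $\E|\Lambda(w)-L/d|\le5\sqrt L/k$ at the ends of each block. As $x$ and $x'$ are uniform, the probability that any reduction is needed is at most
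\[
\frac{2k}L\cdot\frac{5\sqrt L}{\eps ak}\le\frac{\eta^2}2 .
\]
This proves (b).
\end{proof}

For the rest of the paper, let $G$ be as in Theorem~\ref{work} and let $T$ be a tree with $k$ edges. Let $T_0$ and $B$ be given by Lemma~\ref{skeleton}. A \emph{small dense subgraph} of $G$ is a subgraph $G_1$ on at most $Ck$ vertices with $d(G_1)\ge(1+\delta/2)k$.

\subsection{Hosts with a small dense subgraph}

We may take $G_1$ to be robust, and hence a host. Let $\xi\ll\xi'\ll1/C$, and take a $\xi$-regular partition of its underlying simple graph into $m\ge1/\xi$ clusters. Keep only the edges in regular pairs of density at least $\xi'$. What remains has a robust subgraph $G'$ with $d(G')\ge(1+\delta/4)k$. Set $L_0:=2m+2$.

Each vertex $z$ of $G'$ has at least $k/2$ neighbours in $G'$. So it is adjacent in $G'$ to at least a $1/(2C)$-fraction of some cluster $V_z$. Suppose that distinct vertices $z,z'$ are joined by an even walk in $G'$. Then $V_z$ and $V_{z'}$ are joined by an even walk in the reduced graph, and hence by one of length exactly $2m$.

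Start with the neighbours of $z'$ in $V_{z'}$ and go backwards along this walk. In each cluster, keep the vertices adjacent to at least a $\xi'/2$-fraction of the set kept last. By regularity, this discards at most a $\xi$-fraction of the cluster. So $G_1$ has $\Omega(k^{L_0-1})$ walks of length $L_0$ from $z$ to $z'$. By $t$-boundedness, only $O(k^{L_0-2})$ of them repeat an item, and the same bound holds for those that use a given item other than $z,z'$.

Let $W_0$ be an $\eps^2$-random set of items. By Lemma~\ref{conc} and a union bound, the following hold with probability $1-o(1)$.
\begin{enumerate}[(i)]
\item Any $z,z'$ as above are joined by $\Omega(k^{L_0-1})$ rainbow paths of length $L_0$ in $G_1$ whose other items lie in $W_0$.
\item Each vertex of $G_1$ is the tail of at least $\eps^4tk/4$ arcs $e$ of $G_1$ with $I(e)\subseteq W_0$.
\item At each vertex of $G'$, at most a $3\eps^2$-fraction of the arcs of $G'$ leaving it have an item in $W_0$.
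\end{enumerate}

Call a segment \emph{long} if its length is at least $L_0/\eps^5$, and \emph{short} otherwise. In each long segment, choose a subpath of length $L_0$, called a \emph{gap}, so as to minimise the number of edges in the trees of $T-E(T_0)$ hanging from its interior. These trees have at most $\eps^5k$ edges in total.

Obtain $F$ from $T$ by deleting the interiors of the gaps, the trees hanging from them, and the edges of the short segments. The roots of $F$ are the vertices of $B$ and of the short segments. There are boundedly many roots, one in each component, and we put them in one group. By Lemma~\ref{skeleton}, the forest $F$ is as in Section~\ref{forests}.

Take a stationary $T$-walk $\psi$ in $G'$, independent of $W_0$. Let $\varphi$ be its restriction to the roots and the short segments, and let $U$ be the bounded set of items that $\varphi$ uses. Let $W$ consist of the items outside $W_0\cup U$. Let $E_b$ consist of the arcs of $G'$ leaving $\varphi(b)$ with both items in $W$. Let $\cE$ be the event that (i)--(iii) hold and $\varphi$ repeats no item.

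This is a $p$-scaffold in $G'$ with $p=1-\eps^2$. Indeed, (S1) and (S2) follow from stationarity and (iii). For (S3), note that given $\psi$, the set $W$ is a $p$-random set conditioned on missing $U$, an event of probability $\Omega(1)$. As $p\ge k/d(G')+\sqrt\eps$, Lemma~\ref{forestlemma} extends $\varphi$ to $F$ without repeating an item and without using further items of $W_0$.

For each $v\in V(F)$, the vertices $\varphi(v)$ and $\psi(v)$ end walks of equal length from the same vertex of $G'$. Since $L_0$ is even, the images under $\varphi$ of the ends of each gap are joined by an even walk in $G'$. So by (i), we can embed the boundedly many gaps one at a time, using unused items of $W_0$. By (ii) and~\eqref{basic}, we can then embed the trees hanging from the gaps greedily within $W_0$. This gives a rainbow copy of $T$.

\subsection{Hosts without a small dense subgraph}

We now assume that $G$ has no small dense subgraph. We first show that the random walk spreads out.

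\begin{claim}\label{spread}
For all $M\ge C$ and all $y,w\in V(G)$, we have $P^{2M}(y,w)/d(w)\le32/(\eps^2Ck^2)$.
\end{claim}
\begin{proof}
Let $S$ be a nonempty set with $\sum_{w\in S}d(w)\le Ck^2/2$. Then $|S|\le Ck$, so $S$ spans fewer than $(1+\delta/2)tk|S|/2$ edges. By Observation~\ref{rob}, at least $\delta tk|S|/4$ edges leave $S$. So at least an $\eps$-fraction of the arcs with tail in $S$ have their head outside $S$.

We use the inner product of Theorem~\ref{cheeger}. Set $u_j(w):=P^j(y,w)/d(w)$. Then $u_{j+1}=Pu_j$, the norms $\|u_j\|$ do not increase, and $\|u_1\|^2\le4/k^2$. Set $s:=4/(Ck^2)$, and choose $1\le j\le C$ with $\|u_j\|^2-\|u_{j+1}\|^2\le s$. For $u:=u_j+u_{j+1}$ we have
\[
\langle u,(I-P)u\rangle=\langle u_j,(I+P)(I-P^2)u_j\rangle\le2s .
\]
The same bound holds for $f:=(u-s)_+$, since truncation does not increase differences along edges. As $\sum_wd(w)u(w)=2$, the degrees on the support of $f$ add up to at most $2/s=Ck^2/2$. So Theorem~\ref{cheeger} gives
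\[
\|u_M\|^2\le\|u\|^2\le\|f\|^2+4s\le8s/\eps^2 .
\]
Finally, $P^{2M}(y,w)/d(w)$ is the inner product of the functions $u_M$ belonging to $y$ and to $w$. The claim follows by the Cauchy--Schwarz inequality.
\end{proof}

Let $\gamma^j_\rho(w)$ be the probability that step $j+1$ of the walk from $w$ uses the item $\rho$. The vector $\gamma^j(w)$ has entries at most $2/k$ and sum $2$, and $\gamma^j=P^j\gamma^0$. So, in the Euclidean norm, the numbers $A_j:=\E_\pi\|\gamma^j\|^2$ do not increase, and $A_0\le4/k$. Among the first $\lceil4/\theta^3\rceil$ terms of the sequence $C,C^2,C^4,\dots$ we can therefore find an $M$ with
\[
A_M-A_{M^2}\le\theta^3/k .
\]
Fix this $M$, and note that it is bounded. Call an item $\rho$ \emph{exposed at $w$} if $\gamma^{2M}_\rho(w)\ge\theta/k$.

\begin{claim}\label{exposed}
Let $M\le j\le M^2/2$. Let $y,w$ be the ends of a stationary walk of length $j$, and let $e$ be a random arc leaving $w$.
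\begin{enumerate}[(a)]
\item The probability that some $\rho\in I(e)$ has $|\gamma_\rho^j(y)-\gamma_\rho^{2M}(w)|\ge\theta/(2k)$ is at most $16\theta$.
\item The probability that both items of $e$ are exposed at $w$ is at most $17\theta$.
\end{enumerate}
\end{claim}
\begin{proof}
By reversibility,
\[
\E\|\gamma^j(y)-\gamma^{2M}(w)\|^2=A_j+A_{2M}-2A_{j+M}\le2\theta^3/k .
\]
So the expected number of items satisfying the inequality in (a) is at most $8\theta k$. Each of them lies in $I(e)$ with probability at most $2/k$. This proves (a).

For (b), we may take $j=2M$. Outside the event in (a), two exposed items of $e$ both lie in $X:=\{\rho:\gamma_\rho^{2M}(y)\ge\theta/(2k)\}$, and $|X|\le4k/\theta$. By~\eqref{basic}, at most $t|X|^2$ arcs have both items in $X$. Given $y$, Claim~\ref{spread} shows that $e$ is one of them with probability at most $32|X|^2/(\eps^2Ck^2)\le\theta$.
\end{proof}

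\noindent\textbf{Embedding the skeleton.}
In each segment of length at least $2M+L$, choose a subpath whose length is a positive multiple of $L$, leaving between $M$ and $M+L$ edges at either end. Call these subpaths \emph{long paths} and their ends \emph{ports}. Deleting the interiors of the long paths leaves subtrees of $T_0$, which we call \emph{joints}. Each joint has at most $M^2/2$ vertices, and its ports are at distance at least $M$ from $B$. The joints and the long paths are the \emph{pieces}. There are at most $60/\eta$ of them.

Assign the items independently to classes. Each joint has a class of probability $\eta^2$. Each long path of length $\ell$ has a class of probability $\max\{\eta^2,(1+10\eps)\ell/d\}$. The remaining items form a class $W$, of probability $p$. Let $F:=T-E(T_0)$, rooted at $V(T_0)$. Since $d\ge(1+\delta)k$,
\begin{equation}\label{pool}
p\ge1-(1+10\eps)e(T_0)/d-60\eta\ge e(F)/d+\sqrt\eps .
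\end{equation}

We embed each long path in its class by Lemma~\ref{pathlemma}. We embed each joint as a conditioned walk, prescribing for each port the class of its long path, and for everything else the class of the joint.

Given the classes, we couple these embeddings as follows. Root $T_0$ at a vertex of $B$, and process the pieces from the top down. At each port, couple the two laws of its image so that they agree with the largest possible probability. Then draw the lower piece conditionally on its own image of the port. In this way each piece keeps its law. Moreover,
\begin{equation}\label{markov}
\begin{gathered}
\text{given the classes and a joint's image of one of its ports, the joint is}\\
\text{independent of all pieces on the other side of that port.}
\end{gathered}
\end{equation}

Let $\cE_0$ be the event that the two images of each port agree, no long path fails, and the estimates~\eqref{valid} hold for each joint at the image of its top vertex. By Observation~\ref{planted} and Lemma~\ref{pathlemma}, we have $\PP(\cE_0)\ge1-60\eta-o(1)$. On $\cE_0$ we obtain a rainbow embedding $\varphi$ of $T_0$ that avoids $W$. We now complete it to a $p$-scaffold for $F$.

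Condition (S1) follows from Observation~\ref{planted}(a). Using a maximal set of vertices at pairwise distances greater than $\zeta k$, divide $V(T_0)$ into at most $3/\zeta$ groups of diameter at most $2\zeta k$. For $u,u'$ in one group, let $Q$ be the union of the blocks and joints that meet the path from $u$ to $u'$. This is a tree with at most $3\zeta k$ edges.

Given the classes, the image of the top vertex of $Q$ has law at most $O(1)\pi$. On $\cE_0$, each joint is drawn with density $O(1)$ relative to the random walk from the image of its top vertex. Each block is drawn with density at most $\eta^{-7L}$, by Lemma~\ref{pathlemma}(c). So given the classes, the law of $\varphi|_Q$ restricted to $\cE_0$ is at most $O(1)\eta^{-21\zeta k}\le\exp(\sqrt\zeta k)$ times the law of a stationary $Q$-walk. This proves (S3).

\medskip\noindent\textbf{The arcs at heavy roots.}
Define the \emph{main item} of an arc to be its colour if the colour is exposed at its tail, and its head otherwise. Thus the other item is exposed only if both are. Each heavy root $b$ lies in $B$, and hence in a joint. Let $E_b$ consist of the arcs leaving $\varphi(b)$ whose main item lies in $W$ and whose other item is not used by any piece. The second condition of (S2) follows from Observation~\ref{planted}(a). The next claim gives the first.

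\begin{claim}\label{stars}
With probability at least $1-\eps/2$, every heavy root $b$ has $|E_b|\ge(1-\eps)ptd(\varphi(b))$.
\end{claim}
\begin{proof}
Let $J$ be the joint containing $b$, and write $\varphi$ for the embedding of $J$. By Lemma~\ref{conc} and Observation~\ref{planted}(a), outside a negligible event a $(p+o(1))$-fraction of the arcs leaving $\varphi(b)$ have their main item in $W$. We bound the probability that the other item of a random arc $e$ leaving $\varphi(b)$ is used.

Let $y$ be a port of $J$, at distance $j$ from $b$, so that $M\le j\le M^2/2$. We first show that outside a negligible event,
\begin{equation}\label{quenched}
\E\big[\gamma_\rho^0(\varphi(b))\mid\text{classes},\ \varphi(y)\big]\le2\gamma^j_\rho(\varphi(y))+\theta/k\quad\text{for all }\rho .
\end{equation}
Fix a possible image $x$ of $y$, and put $a':=a_J/a_y$. By~\eqref{valid}, a $J$-walk $\psi$ with $\psi(y)=x$ is valid with probability $(1+o(1))a'$. This already gives~\eqref{quenched} for all $\rho$ with $\gamma^j_\rho(x)<\theta a'/(2k)$.

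For each of the $O(k)$ other items $\rho$, apply Lemma~\ref{conc} to these walks, with their probabilities multiplied by $k\gamma^0_\rho(\psi(b))\le2$. The valid walks have weight at most $a'k\gamma^j_\rho(x)+o(1)$, and we divide by $(1+o(1))a'k$. Observation~\ref{planted}(a) lets us pass from fixed $x$ to $\varphi(y)$. This proves~\eqref{quenched}.

Let $U_y$ be the set of at most $3k$ items used by the pieces on the other side of $y$. By~\eqref{markov} and~\eqref{quenched}, the probability that $I(e)$ contains an item $\rho\in U_y$ with $\gamma_\rho^j(\varphi(y))<2\theta/k$ is at most $15\theta+o(1)$. By Claim~\ref{exposed}(a) and Observation~\ref{planted}(a), the probability that $I(e)$ contains an item $\rho$ which has $\gamma_\rho^j(\varphi(y))\ge2\theta/k$ but is not exposed at $\varphi(b)$ is at most $16\theta+o(1)$.

The joint $J$ has at most $30/\eta$ ports and itself uses boundedly many items. By Claim~\ref{exposed}(b), the other item of $e$ is exposed with probability at most $17\theta+o(1)$. Altogether, that item is used with probability at most $1000\theta/\eta$.

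There are at most $1/\eta$ heavy roots. By Markov's inequality, with probability at least $1-1000\theta/(\eta\eps)^2$, none of them loses more than an $\eps^2$-fraction of its arcs in this way. As $p\ge\sqrt\eps$, the claim follows.
\end{proof}

Let $\cE$ be the intersection of $\cE_0$ with the event of Claim~\ref{stars}. We have constructed a $p$-scaffold for $F$, and by~\eqref{pool} we can apply Lemma~\ref{forestlemma}. Neither $W$ nor the arcs of the sets $E_b$ contain an item used by the skeleton. So the resulting extension of $\varphi$ is a rainbow copy of $T$. This completes the proof of Theorem~\ref{work}, and hence of Theorem~\ref{main}. \qed

\end{document}
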